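\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
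\newcommand{\hr}{\tilde{\alpha}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Degree of Subgroup Growth of Split Simple $p$-adic Groups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E07, 11M41, 22E35, 17B20}
\keywords{Subgroup growth, $p$-adic analytic groups, Lie lattices, zeta functions of algebraic groups, polyhedral cones}

\begin{abstract}
We determine the degree of polynomial subgroup growth of $\SL_m(\Zp)$ for all sufficiently large $m$ and all primes $p$. More generally, we treat every compact open subgroup of a split simple group over $\Qp$ whose rank exceeds an absolute constant. The degree is an explicit rational number depending only on the root system, equal to $(3-2\sqrt2)N+\sqrt2/8+o(1)$ in dimension $N$. It is the abscissa of convergence of a weighted sum, over a Weyl group, of generating functions of a polyhedral cone, of the kind used by Berman for zeta functions of algebraic groups. To show that this cone accounts for almost all Lie sublattices, we prove a stability theorem for lattices whose commutator lattice has nearly the least possible volume, and we enumerate the remaining sublattices by means of generic elements. The formula fails in rank one.
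\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $G$ be a split, almost simple algebraic group over $\Qp$, of rank $r$ and dimension $N$. Let $\g$ be its Lie algebra, $L\subset\g$ the $\Zp$-span of a Chevalley basis, and $\Gamma$ a compact open subgroup of $G(\Qp)$. We write $s_n(\Gamma)$ for the number of open subgroups of index at most $n$ in $\Gamma$, and $s_n(L)$ for the number of Lie sublattices of index at most $n$ in $L$. The \emph{degree of subgroup growth}
\[
\alpha(\Gamma):=\limsup_{n\to\infty}\frac{\log s_n(\Gamma)}{\log n}
\]
is the abscissa of convergence of $\zeta_\Gamma(s)=\sum_H|\Gamma:H|^{-s}$.

Du Sautoy \cite{duS93} proved a rationality theorem for $\zeta_\Gamma(s)$, but to calculate $\alpha(\Gamma)$, even for $\Gamma=\SL_m(\Zp)$, has remained a basic problem of the subject; see \cite[Chapters 4 and 16]{LS} for background. The known values come from explicit formulae in dimension three, due to Ilani \cite{Ilani}, du Sautoy \cite{duS00} and Klopsch and Voll \cite{KV}. Put $\theta:=3-2\sqrt2$. In general it is known that $\alpha(\Gamma)$ lies between $\theta N-1$ and $N$. The lower bound comes from the lattices between $p^{2T}L$ and $p^TL$, all of which are Lie lattices; see \cite[Chapter 4]{LS}, and \cite{Brak,BS} for the same construction in other rings. To our knowledge $\alpha(\Gamma)$ has not been found for any $G$ of rank at least two, and the asymptotic behaviour of $\alpha(\Gamma)/N$ was also unknown.

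Let $\Phi$ be the root system of $G$, let $\hr$ be its highest root and $2\rho$ the sum of its positive roots. Let $c$ be the maximum of $\pr{2\rho}{\mu}$ over the real dominant coweights $\mu$ with $\pr{\hr}{\mu}\le1$. For $r\ge4$ its values are
\[
\begin{array}{c|cccc}
\Phi&A_r&B_r&C_r&D_r\\ \hline
c&\lfloor (r+1)^2/4\rfloor&r^2/2&r(r+1)/2&r(r-1)/2.
\end{array}
\]
Put
\begin{equation}\label{gamma}
\gamma:=\max_{k\in\{0,1,\dots,N\}}\frac{k(N-k)+c}{N+k}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $r_0$ such that the following holds whenever $r\ge r_0$. For every prime $p$ and every compact open subgroup $\Gamma$ of $G(\Qp)$ there is a constant $A>0$ such that, for all $n\ge2$,
\begin{enumerate}
\item $A^{-1}n^\gamma\le s_n(L)\le An^\gamma(1+\log n)^A$;
\item $A^{-1}n^\gamma\le s_n(\Gamma)\le An^\gamma(1+\log n)^A$.
\end{enumerate}
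In particular $\alpha(\Gamma)=\gamma$.
\end{theorem}

\begin{corollary}
For all $m>r_0$ and all primes $p$,
\[
\alpha(\SL_m(\Zp))=\max_{0\le k<m^2}\frac{k(m^2-1-k)+\lfloor m^2/4\rfloor}{m^2-1+k}.
\]
\end{corollary}

As $r\to\infty$ we have $c\sim N/4$ and $\gamma=\theta N+\sqrt2/8+o(1)$. So the classical construction has the right leading term, but does not give the right value. The constant $r_0$ is effective, although our proof makes it very large and we have not computed it. Groups of smaller rank, including the exceptional ones, are not covered. Some restriction is necessary, as Section~\ref{counter} shows, and we ask how much.

\begin{question}
Is $\alpha(\Gamma)=\gamma$ whenever $r\ge2$?
\end{question}

Our count of the main term resembles the method of Berman \cite{Berman}, which builds on work of Igusa \cite{Igusa} and of du Sautoy and Lubotzky \cite{duSL}. He uses the $p$-adic Bruhat decomposition \cite{IM} to write the zeta function of an algebraic group as a weighted sum of generating functions over a polyhedral cone, and accommodates weights that are only piecewise linear by subdividing the cone. The Lie sublattices of $L$ do not form an orbit of an algebraic group. However, the triples $(\Lambda,T,R)$ in which $\Lambda$ is conjugate to $L$ and
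\begin{equation}\label{sandwich}
p^{2T}\Lambda\subseteq R\subseteq p^T\Lambda\subseteq L
\end{equation}
are enumerated by just such a sum, for the product of $\GL_N$ and the adjoint group of $G$. The number $\gamma$ is read off from the edges of the cone. We measure the failure of \eqref{sandwich} by a piecewise linear function, the \emph{defect}, and prove that the number of Lie sublattices decays exponentially with it.

This last step needs two tools not found in \cite{Berman}. The first, Proposition~\ref{stability}, says that a lattice whose commutator lattice has nearly minimal volume is close to a multiple of a conjugate of $L$. Its proof combines the variational method of Kempf and Ness \cite{KN} with a Casimir computation as in \cite{Kostant}. A related inequality for subspaces was applied to subgroup growth in positive characteristic by Ab\'ert, Nikolov and Szegedy \cite{ANS}. The second, Lemma~\ref{container}, confines a Lie lattice between two lattices that are nearly determined by a few of its elements. This idea goes back to Sims's enumeration of $p$-groups \cite{Sims} and to the container method \cite{BMS,ST}. Differentiating a relation at a point of maximal rank is a device of Flanders \cite{Flanders}, which has been applied to trilinear forms over fields in \cite{AKZ,CM}.

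Section~\ref{cones} treats the cone and proves the lower bound. Sections~\ref{commutators} and~\ref{generic} develop the two tools. Theorem~\ref{main} is proved in Section~\ref{proof}, and Section~\ref{counter} concerns rank one.

A \emph{lattice} is a $\Zp$-lattice of full rank in $\g$, and $[X,X']$ denotes the span of the brackets. Our notation is as follows.
\[
\begin{array}{l|l}
v&\text{the valuation, with }v(p)=1\\
a_+&\max(a,0)\\
h&\text{the dual Coxeter number of }\Phi\\
\cL&\text{the orbit of $L$ under the adjoint group }\Gad(\Qp)\\
d(X,X')&\log_p|X+X':X'|\\
D(X,X')&d(X,X')+d(X',X)\\
\ell(X)&d(L,X)-d(X,L),\text{ so that $X$ has volume }p^{-\ell(X)}\\
(x,y),\ X^*&\text{the Killing form, and the dual lattice of }X\\
\omega(x,y,z)&([x,y],z)\\
C&\text{a positive absolute constant, not always the same}\\
O(1)&\text{a quantity bounded in terms of $\g$, $p$ and }\Gamma
\end{array}
\]
The function $d$ satisfies the triangle inequality. We have $d(X^*,X'^*)=d(X',X)$ and $\ell(X^*)=-\ell(X)+O(1)$. If $\Lambda\in\cL$ then $\ell(\Lambda)=0$, $\Lambda\subseteq\Lambda^*$ and $D(\Lambda,\Lambda^*)=O(1)$. A lattice has at most $p^{Nk}$ sublattices, and at most $p^{Nk}$ overlattices, of index at most $p^k$. We say that $X$ has \emph{type} $\lambda_1\le\dots\le\lambda_N$ relative to $\Lambda$ if $X=\bigoplus\Zp p^{\lambda_i}x_i$ for some basis $(x_i)$ of $\Lambda$.

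Until Section~\ref{counter} we assume that $r$ exceeds a suitable absolute constant. Then $\Phi$ is classical, and
\[
r\ge\sqrt{N/3},\qquad \sqrt{N/2}\le h\le2\sqrt N,\qquad c\le N/2.
\]

\section{Generating functions over cones}\label{cones}

By the Cartan decomposition, each $\Lambda\in\cL$ lies in $\Gad(\Zp)\mu(p)L$ for a unique dominant coweight $\mu$, which we call its \emph{position}. Its type relative to $L$ consists of the numbers $\pr{\alpha}{\mu}$, $\alpha\in\Phi$, and $r$ zeros. Let $W$ be the Weyl group and $|w|$ the length of $w\in W$. By \cite{IM} (compare \cite[Section 4]{Berman}), the number of lattices in position $\mu$ is
\begin{equation}\label{cartan}
p^{\pr{2\rho}{\mu}}\sum_w p^{-|w|},
\end{equation}
the sum being over those $w$ such that $\pr{\alpha}{\mu}>0$ for all simple roots $\alpha\in w(\Phi^-)$. The same formula for $\GL_N$ shows that the number of lattices of type $\lambda$ relative to a given one is at most
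\begin{equation}\label{cartanGL}
N!\,p^{\sum_{j\in\Z}n_j(N-n_j)},\qquad n_j:=\#\{i:\lambda_i\ge j\}.
\end{equation}
It also shows that the sum of $|L:R|^{-s}$ over the triples \eqref{sandwich} is
\[
\sum_{w\in W\times\mathrm{Sym}(N)}p^{-|w|}\sum_{(\mu,T,\lambda)\in\mathcal C_w}
p^{\pr{2\rho}{\mu}+\sum_{i<j}(\lambda_j-\lambda_i)-s\sum_i\lambda_i}.
\]
Here $\mathcal C_w$ is the set of lattice points of the cone
\[
\mu\text{ dominant},\qquad \pr{\hr}{\mu}\le T\le\lambda_1\le\dots\le\lambda_N\le2T,
\]
with the walls prescribed by $w$ removed. The section $T=1$ of this cone is a product of two simplices, and the second has vertices $(1^{N-k},2^k)$. So the abscissa of convergence of the sum is $\gamma$.

We shall use the identity
\begin{equation}\label{square}
\theta m(m+k)-k(m-k)=\bigl(k-(\sqrt2-1)m\bigr)^2.
\end{equation}
It gives $|\gamma-\theta N|\le1$, so $N/6+1\le\gamma\le N/5$. Moreover \eqref{gamma} is equivalent to
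\begin{equation}\label{gamma2}
\max_{k\in\{0,\dots,N\}}k(N-\gamma-k)=\gamma N-c,
\end{equation}
and both maxima are attained at an integer within $1$ of $(\sqrt2-1)N$.

\begin{proposition}\label{lower}
We have $s_n(L)\ge p^{-O(1)}n^\gamma$.
\end{proposition}

\begin{proof}
Let $k$ attain the maximum in \eqref{gamma} and put $a=N-k\ge0.55N$. We claim that $[V,V]=\g$ for $V$ in a dense Zariski open subset of the Grassmannian of $a$-dimensional subspaces. If $[V,V]\ne\g$ then $V$ is isotropic for $\omega(x,\cdot,\cdot)$, for some $x\ne0$. This form has rank $2m$ with $2\le m\le N/2$ (see Lemma~\ref{casimir}(1)). So $V$ lies in one of its maximal isotropic subspaces, which have codimension $m$ and form a variety of dimension $m(m+1)/2$. For given $x$, such $V$ have codimension at least $am-m(m+1)/2\ge2a-3\ge N$. Since $x$ varies in a projective space of dimension $N-1$, the claim follows.

Hence there are a constant $\kappa_1$ and a non-empty open set of direct summands $V$ of $L$, of rank $a$, with $[V,V]\supseteq p^{\kappa_1}L$. They have at least $p^{Tk(N-k)-O(1)}$ reductions modulo $p^T$. Let $T$ be even. Then $T$ times a vertex of the simplex defining $c$ is a coweight, so by \eqref{cartan} at least $p^{cT}$ lattices $\Lambda=gL\in\cL$ satisfy $p^T\Lambda\subseteq L$. Each $R=g(p^TV+p^{2T}L)$ is a Lie sublattice of $L$ of index $p^{(N+k)T}$. As $p^{2T+\kappa_1}\Lambda\subseteq[R,R]\subseteq p^{2T}\Lambda$, it arises from $O(1)$ lattices $\Lambda$. We obtain $p^{\gamma(N+k)T-O(1)}$ distinct sublattices.
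\end{proof}

For the upper bound we need two estimates that remain valid outside the cone.

\begin{lemma}\label{conjugates}
For integers $T,\xi\ge0$, the number of $\Lambda\in\cL$ with $d(p^T\Lambda,L)\le\xi$ is at most $(T+\xi+2)^{O(1)}p^{cT+h\xi}$.
\end{lemma}

\begin{proof}
The function $F_T(\mu)=\sum_{\alpha\in\Phi}(\pr{\alpha}{\mu}-T)_+$ is $W$-invariant. If $\Lambda$ has position $\mu$ then $F_T(\mu)=d(p^T\Lambda,L)$ and $F_0(\mu)=\pr{2\rho}{\mu}$. Since $\pr{\hr}{\mu}\le T+\xi$, it suffices by \eqref{cartan} to prove
\[
F_0(\mu)\le c(T+1)+hF_T(\mu).
\]
We use induction on $F_T(\mu)$, and may take $\mu$ dominant. The case $\pr{\hr}{\mu}\le T+1$ follows from the definition of $c$. Otherwise replace $\mu$ by $\mu-\hr^\vee$. The roots other than $\pm\hr$ whose values change come in pairs $\{\alpha,\alpha-\hr\}$, and the two values in a pair move towards each other by $1$. By convexity their contribution to $F_T$ does not increase. The contribution of $\pm\hr$ drops by $2$. Meanwhile $F_0$ drops by at most $\pr{2\rho}{\hr^\vee}=2h-2$.
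\end{proof}

Birkhoff's formula (see \cite{Butler}) has the following consequence. In an abelian $p$-group of type $\nu$ with at most $N$ generators, the number of subgroups with quotient of type $\pi$ is at most
\begin{equation}\label{birkhoff}
4^Np^{\sum_j\pi'_j(\nu'_j-\pi'_j)},
\end{equation}
where a prime denotes the conjugate partition. Put $\gamma_J:=(\gamma N-c)/(N-J)$.

\begin{lemma}\label{between}
Let $0\le J\le\gamma$, and let $S\subseteq M$ be lattices such that $M/S$ is generated by $N-J$ elements. The number of lattices between $S$ and $M$ of index $p^u$ in $M$ is at most
\[
(u+2)^{O(1)}p^{(\gamma-J)u+\gamma_J(\ell(S)-\ell(M))}.
\]
\end{lemma}

\begin{proof}
The function $F(m)=\max_{k\in\{0,\dots,N\}}k(m+J-\gamma-k)$ is convex. We have $F(0)=0$ and, by \eqref{gamma2}, $F(N-J)=\gamma N-c$. Hence $k(m-k)\le(\gamma-J)k+\gamma_Jm$ for integers $0\le k\le m\le N-J$. Apply this to each term of the exponent in \eqref{birkhoff}, and sum over $\pi$.
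\end{proof}

\section{Lattices with small commutator}\label{commutators}

This section is devoted to the following result.

\begin{proposition}\label{stability}
\begin{enumerate}
\item For all lattices $X,X'$ we have
\[
\ell([X,X'])\le\ell(X)+\ell(X')+O(1).
\]
\item Let $P,Q$ be lattices with $[P,P]\subseteq Q$. There are $\Lambda\in\cL$ and $T\in\Z$ such that
\[
D(P,p^T\Lambda)+D(Q,p^{2T}\Lambda)\le CN^{1/4}\bigl(2\ell(P)-\ell(Q)\bigr)+O(1).
\]
\end{enumerate}
\end{proposition}

We prove an analogue over $\C$ and then transfer it. Let $\g_\C$ be the complex simple Lie algebra of type $\Phi$. Give it the Hermitian norm for which a basis $(e_i)$ of the compact form with $(e_i,e_j)=-\delta_{ij}$ is orthonormal. Operators and trilinear forms carry the Hilbert--Schmidt norm. For a triple $H=(H_1,H_2,H_3)$ of operators put $\|H\|^2=\sum\|H_i\|^2$ and
\[
(H\omega)(x,y,z):=\omega(H_1x,y,z)+\omega(x,H_2y,z)+\omega(x,y,H_3z).
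\]
Let $\mathfrak s$ be the space of triples $(\ad x+t_i)_{i=1}^3$ with $x\in\g_\C$ and $t_1+t_2+t_3=0$.

\begin{lemma}\label{casimir}
\begin{enumerate}
\item We have $\|\ad x\|=|x|$ and $|[x,y]|^2\le(2/h)|x|^2|y|^2$. In particular $\ad x$ has rank at least $h/2$ if $x\ne0$.
\item If $H$ is orthogonal to $\mathfrak s$ then $\|H\omega\|^2\ge\frac14\|H\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equality is the definition of the Killing form. A long root has squared length $1/h$, so for $x$ in the compact form $\ad x$ has operator norm at most $h^{-1/2}|x|$. For general $x$, take real and imaginary parts.

(2) Put $\Psi(X)=-\sum_k(\ad e_k)X^{t}(\ad e_k)$, where $X^t$ is the transpose in the basis $(e_i)$. Expanding the square gives
\begin{equation}\label{form}
\|H\omega\|^2=\sum_i\|H_i\|^2+\sum_{i\ne j}\pr{\Psi H_i}{H_j}.
\end{equation}
Let $\Omega$ be the Casimir operator, which acts as $1$ on $\g_\C$. Then $\Psi$ equals $1-\Omega/2$ on symmetric matrices and $\Omega/2-1$ on skew matrices. The skew matrices form $\bigwedge^2\g_\C$, the sum of $\ad\g_\C$ and the kernel of the bracket, on which $\Omega=2$ \cite{Kostant}. So $\Psi$ has the eigenvalues $-1/2$ and $0$ on these two summands.

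On scalar matrices $\Psi=1$. Any other constituent of the symmetric square has a non-zero highest weight in the root lattice, which therefore lies between the highest short root and $2\hr$ in the dominance order. The values of $\Omega$ at these two weights are at least $1/2$ and exactly $2+2/h$, respectively. So the remaining eigenvalues of $\Psi$ lie in $[-1/4,3/4]$.

An eigenvalue $\psi$ of $\Psi$ gives the form \eqref{form} the eigenvalue $1+2\psi$ on triples with equal entries, and $1-\psi$ on triples with sum zero. Thus the kernel of the form is $\mathfrak s$, and its other eigenvalues are at least $1/4$.
\end{proof}

A trilinear form has three \emph{flattenings}, each an $N\times N^2$ matrix. For invertible operators $g_1,g_2,g_3$ we write $\omega_{\boldsymbol g}$ for the form $\omega(g_1\cdot,g_2\cdot,g_3\cdot)$. It does not change if $(g_i)$ is replaced by $(t_igg_i)$, where $g\in\Gad$ and $t_1t_2t_3=1$. We call such a triple \emph{equivalent} to $(g_i)$. Put $\eta=(2/h)^{1/2}$.

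\begin{lemma}\label{complex}
Let $g_i\in\GL(\g_\C)$, and suppose that the singular values of the three flattenings of $\omega_{\boldsymbol g}$ lie in $[K^{-1},K]$. Put $\delta=-\log|\det g_1g_2g_3|$. Then $\delta\ge-NK^2$, and some equivalent triple has the form $(e^{-H_i}k_i)$, with $k_i$ unitary, $H_i$ Hermitian and
\[
\|H\|\le52\eta(\delta+NK^2)+9\eta^{-1}\log K.
\]
\end{lemma}

\begin{proof}
The equivalence class is closed and $\|H\|$ is a proper function on it, so we may minimize $\|H\|$. For Hermitian $X$, the derivative of $\|H_i\|^2$ along $g_i\mapsto e^{tX}g_i$ is $-2\operatorname{tr}(H_iX)$. As $\mathfrak s$ is spanned by its Hermitian elements, the minimizer is orthogonal to $\mathfrak s$.

Choose orthonormal eigenbases $(x_i)$, $(x'_j)$, $(x''_k)$ of $H_1,H_2,H_3$, with eigenvalues $a_i,a'_j,a''_k$. Put $\pi_{ijk}=|\omega(x_i,x'_j,x''_k)|^2$ and $\sigma_{ijk}=a_i+a'_j+a''_k$. By Lemma~\ref{casimir}(1), the sum of $\pi_{ijk}$ over any two indices is $1$, and its sum over one index is at most $\eta^2$. By hypothesis, for each $i$,
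\begin{equation}\label{moment}
K^{-2}\le\sum_{j,k}\pi_{ijk}e^{-2\sigma_{ijk}}\le K^2.
\end{equation}
The upper bound, together with the inequalities of Jensen and Cauchy--Schwarz, gives
\[
-a_i\le\sum_{j,k}\pi_{ijk}(a'_j+a''_k)+\log K\le2\eta\|H\|+\log K.
\]
The same holds for $-a'_j$ and $-a''_k$. By the lower bound in \eqref{moment}, for each $i$ some $\sigma_{ijk}$ is at most $\log K$. Hence $a_i\le4\eta\|H\|+3\log K$, and likewise for $a'_j$ and $a''_k$. So $|\sigma_{ijk}|\le12\eta\|H\|+9\log K$ for all $i,j,k$.

Next, $\sum\pi_{ijk}\sigma_{ijk}=\delta$ and $|\sigma|\le\sigma+e^{-2\sigma}$, so $\sum\pi_{ijk}|\sigma_{ijk}|\le\delta+NK^2$. By Lemma~\ref{casimir}(2),
\[
\tfrac14\|H\|^2\le\|H\omega\|^2=\sum\pi_{ijk}\sigma_{ijk}^2\le(12\eta\|H\|+9\log K)(\delta+NK^2).
\]
Thus either $\eta\|H\|\le9\log K$ or $\|H\|\le52\eta(\delta+NK^2)$.
\end{proof}

Call a triple of lattices \emph{tight} if $A_i^*=[A_j,A_k]$ whenever $\{i,j,k\}=\{1,2,3\}$. Fix a rational number $\varepsilon\in[52\eta,53\eta]$, and note that $2\varepsilon\sqrt{3N}\le CN^{1/4}$.

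\begin{lemma}\label{tight}
Let $(A_1,A_2,A_3)$ be tight and put $\delta=\sum\ell(A_i)$. There are $\Lambda\in\cL$ and integers $T_i$ with sum zero such that
\[
\sum_iD(A_i,p^{T_i}\Lambda)\le2\varepsilon\sqrt{3N}\,\delta+O(1).
\]
\end{lemma}

\begin{proof}
We use the Chevalley basis, in which $\omega$ and $\Gad$ are defined over $\Q$. Fix a finite set $\Theta\subset\Q^{3N}$ of vectors of length at most $1$ such that $\max_{\vartheta\in\Theta}\vartheta\cdot x\ge|x|/2$ for all real $x$. For a triple $\boldsymbol g$ of invertible matrices over a valued field, let $\lambda(\boldsymbol g)$ be the vector of the $3N$ valuations of their elementary divisors, listed increasingly for each matrix. These are determined by the valuations of the minors. So the following is a first-order sentence about valued fields.
\begin{quote}
$(*)$ If $\omega_{\boldsymbol g}$ has integral coefficients and each of its flattenings has a maximal minor which is a unit, then some triple $\boldsymbol g'$ equivalent to $\boldsymbol g$ satisfies $\vartheta\cdot\lambda(\boldsymbol g')\le\varepsilon\,v(\det g_1g_2g_3)$ for all $\vartheta\in\Theta$.
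\end{quote}
Fix a non-principal ultrafilter on $\mathbb N$. The ultrapower of $\C$ carries the valuation $-\log|\cdot|$, taken modulo bounded quantities. Singular values are determined by minors up to bounded factors, so Lemma~\ref{complex} shows that $(*)$ holds in this field. The theory of algebraically closed, non-trivially valued fields of residue characteristic zero is complete \cite{Robinson}. Hence $(*)$ holds in all such fields.

Suppose that the lemma is false, and choose tight triples for which the least admissible additive constant tends to infinity. Writing $A_i=g_iL$, we see that tightness is the hypothesis of $(*)$. Since $\Qp$ has finitely many extensions of each degree, the union of the ultrapowers of its finite extensions is algebraically closed. Give it the valuation $v$ modulo bounded quantities, which has residue characteristic zero, and apply $(*)$. After passing to a subsequence, we obtain one finite Galois extension $F/\Qp$ and equivalent triples $\boldsymbol g'$ over $F$ with
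\begin{equation}\label{overF}
|\lambda(\boldsymbol g')|\le2\varepsilon\delta+O(1).
\end{equation}
For the rest of the proof $O(1)$ means bounded along this subsequence.

It remains to descend to $\Qp$. The additive norms on $\g\otimes F$ form the extended building $\mathcal N$ of $\GL_N(F)$, a complete $\mathrm{CAT}(0)$ space \cite{GI,BT}. Any two norms have a common splitting basis. In this basis their distance is Euclidean and the geodesic between them is linear. Let $\mathcal Z\subset\mathcal N^3$ consist of the triples $(\nu-T_i)_i$, where the real numbers $T_i$ have sum zero, $\nu$ has the same volume as the norm of $L$, and $\nu([x,y])\ge\nu(x)+\nu(y)$ for all $x,y$. In a splitting basis these conditions are linear equations and inequalities. So $\mathcal Z$ is closed, convex and Galois invariant.

By \eqref{overF}, the point of $\mathcal N^3$ defined by $(A_i)$ lies within $2\varepsilon\delta+O(1)$ of $\mathcal Z$. The nearest point $(\nu-T_i)_i$ is unique, hence fixed by the Galois group. Thus $\{x:\nu(x)\ge0\}$ is a Galois invariant Lie lattice over the integers of $F$. Taking traces shows that its intersection $\Lambda_0$ with $\g$ spans a sublattice of bounded index. So $\Lambda_0$ is a Lie lattice with $\ell(\Lambda_0)=O(1)$. After rounding the $T_i$, the required inequality holds with $\Lambda_0$ in place of $\Lambda$, by Cauchy--Schwarz.

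Finally, every compact subgroup of $\Gad(\Qp)$ is conjugate into one of finitely many maximal compact subgroups \cite{BT}. So after a conjugation we may assume that the automorphisms $\exp(p^2\ad x)$ of $\Lambda_0$, for $x\in\Lambda_0$, lie in a fixed compact set. Their eigenvalues are congruent to $1$ modulo $p^2$, so by the Cayley--Hamilton theorem their logarithms are bounded. Hence $\Lambda_0\subseteq p^{-O(1)}L$, and therefore $D(\Lambda_0,L)=O(1)$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stability}]
Suppose that $\omega(B_1,B_2,B_3)\subseteq\Zp$. Put successively $A_1=[B_2,B_3]^*$, $A_2=[A_1,B_3]^*$ and $A_3=[A_1,A_2]^*$. Then $A_i\supseteq B_i$ and $(A_i)$ is tight. Lemma~\ref{tight} shows that $\sum\ell(B_i)\ge\sum\ell(A_i)\ge-O(1)$, and hence also that
\[
\sum_iD(B_i,p^{T_i}\Lambda)\le CN^{1/4}\sum_i\ell(B_i)+O(1).
\]
For (1) take $(B_i)=(X,X',[X,X']^*)$. For (2) take $(B_i)=(P,P,Q^*)$ and $T=T_1$, and note that $N|T_3+2T|=N|T_1-T_2|\le D(P,p^{T_1}\Lambda)+D(P,p^{T_2}\Lambda)$.
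\end{proof}

\section{Generic elements}\label{generic}

Let $\cY$ be a free $\Zp$-module of rank at most $N^2$. We say that a property holds for \emph{generic} $y\in\cY$ if it holds outside a set of relative Haar measure at most $1/(10N)$. For a non-zero polynomial $F$ on $\cY$, let $v(F)$ be the least valuation of a coefficient. There is an integer $\kappa_0=O(1)$ such that, whenever $\deg F\le2N$,
\begin{equation}\label{gauss}
v(F(y))\le v(F)+\kappa_0\quad\text{for generic }y.
\end{equation}
Indeed, the polynomials with $v(F)=0$ form a compact set, and the measure of $\{y:v(F(y))>k\}$ is locally constant in $F$ and decreases to zero as $k\to\infty$. Put $\kappa=3\kappa_0$. We write $\partial_z$ for the derivative in the direction $z$.

\begin{lemma}\label{derivative}
Let $\cU$ be a finitely generated $\Zp$-module of polynomial maps $\cY\to\g$ of degree at most $2$, containing the constant maps with values in some lattice. Put $\cU(y)=\{u(y):u\in\cU\}$. For generic $y$, every $w\in\cU$ with $w(y)=0$ has the following properties.
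\begin{enumerate}
\item $p^\kappa\partial_zw(y)\in\cU(y)$ for all $z\in\cY$.
\item There are $u_1,\dots,u_N\in\cU$ and linear forms $\phi_i:\cY\to\Zp$ such that, for all $z,z'\in\cY$,
\[
p^\kappa\partial_z\partial_{z'}w(y)\equiv\sum_i\bigl(\phi_i(z)\partial_{z'}u_i(y)+\phi_i(z')\partial_zu_i(y)\bigr)\pmod{\cU(y)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Among the polynomials $\det(u_1,\dots,u_N)$ with $u_i\in\cU$, choose $F_0$ with $v(F_0)$ minimal. Let $y$ satisfy \eqref{gauss} for $F_0$. Choose $u_i\in\cU$ whose values at $y$ form a basis of $\cU(y)$, and let $F$ be their determinant. Then $v(F(y))\le v(F_0)+\kappa_0$. By Cramer's rule $w=\sum q_iu_i$, where $q_i=F_i/F$ and all coefficients of $F$ and $F_i$ have valuation at least $v(F_0)$. So the first and second derivatives of $q_i$ at $y$ have valuation at least $-\kappa$. Also $q_i(y)=0$. Both assertions now follow from the product rule, with $\phi_i(z)=p^\kappa\partial_zq_i(y)$.
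\end{proof}

For $\Lambda\in\cL$, $x\in\g$ and a lattice $X$, put
\[
\tau_\Lambda(x):=d(\Lambda+[x,\Lambda],\Lambda),\qquad\tau_\Lambda(X):=\max_{x\in X}\tau_\Lambda(x).
\]

\begin{lemma}\label{hull}
Given $\Lambda\in\cL$ and $s\ge0$, there is a set of at most $p^{C\sqrt Ns+O(1)}$ lattices $\widehat X\supseteq\Lambda$, each with $d(\widehat X,\Lambda)\le2s+O(1)$, such that every lattice $X$ with $\tau_\Lambda(X)\le s$ lies in one of them.
\end{lemma}

\begin{proof}
For $x$ with $\tau_\Lambda(x)\le s$, put $K^-=\{l\in\Lambda:[x,l]\in\Lambda\}$, $K^+=\Lambda+[x,\Lambda]$ and
\[
\widehat X=\{z\in\g:p^\kappa[z,K^-]\subseteq K^+\}\supseteq\Lambda.
\]
Since $\ell(K^-)=-\ell(K^+)\le s$, Proposition~\ref{stability}(1) gives $\ell(\widehat X)\ge-2s-O(1)$. If $x$ is generic in $X$, then $X\subseteq\widehat X$ by Lemma~\ref{derivative}(1), applied to the maps $y\mapsto l'+[y,l]$ with $l,l'\in\Lambda$.

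The lattice $\widehat X$ depends only on $x$ modulo $\Lambda$. The rank bound in Lemma~\ref{casimir}(1) holds over any field of characteristic zero. By the compactness of $L\setminus pL$, it gives $\tau_\Lambda(x)\ge kh/2-O(1)$ for $x\notin p^{1-k}\Lambda$. So there are at most $p^{2Ns/h+O(1)}$ classes $x+\Lambda$ to consider.
\end{proof}

The next lemma is where we use that the lattice being counted is closed under the bracket. Put $j=\lceil N^{2/3}\rceil$, and write elements of $\g^{3j}$ as $\by=(y_i,y'_i,y''_i)_{i=1}^j$.

\begin{lemma}\label{container}
Let $S_0\subseteq M_0$ be lattices. For $\by\in M_0^{3j}$ put
\[
S=S_0+\sum_{i,k}\Zp[y_i,y'_k],\qquad f=\ell(S_0)-\ell(S).
\]
There is a set $\mathcal P(\by)$ of at most $p^{f+O(1)}$ sublattices of $M_0$, depending only on $S_0$, $M_0$ and $\by$, with the following property. If $R$ is a Lie lattice between $S_0$ and $M_0$, then for at least half of all $\by\in R^{3j}$ there are $P\in\mathcal P(\by)$ and a lattice $Q\supseteq S+[P,P]$ such that
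\[
d(R,P)\le3N^{-1/3}f+O(1),\qquad d(Q,S)\le d(M_0,P)/j+O(1).
\]
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be the $\Zp$-spans of the $y_i$ and of the $y'_k$. The matrices $(t_{ik})$ over $\Zp$ with $\sum t_{ik}[y_i,y'_k]\in S_0$ form a submodule $\mathcal T$ of index $p^f$ in $\Zp^{j\times j}$. Hence their columns span a submodule of index at most $p^{f/j}$ in $\Zp^j$, and so do their rows. Let $\fa\subseteq Y$ be spanned by the elements $p^\kappa\sum_it_{ik}y_i$, and $\fa'\subseteq Y'$ by the elements $p^\kappa\sum_kt_{ik}y'_k$, for $t\in\mathcal T$. Both have index at most $p^{f/j+O(1)}$, and neither depends on $R$.

Apply Lemma~\ref{derivative} on $R^{2j}$ to the module spanned by the constants in $S_0$ and the maps $[y_i,y'_k]$. Each $t\in\mathcal T$ gives a map $w$ vanishing at our point, which we take to be generic. Part (1) shows that
\[
[\fa,R]\subseteq S,\qquad[R,\fa']\subseteq S.
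\]
Some entry of some member of $\mathcal T$ has valuation at most $f/j^2$. After scaling, that entry is $t_{ik}=p^{\lfloor f/j^2\rfloor}$. Put $\beta=p^\kappa t_{ik}$. Differentiating with respect to $y_i$ and $y'_k$, part (2) provides linear maps $\phi:R\to Y$ and $\phi':R\to Y'$ such that
\[
\beta[z,z']\equiv[\phi z,z']+[z,\phi'z']\pmod S\qquad(z,z'\in R).
\]
Put $\pi=\beta-\phi$ and $R'=\phi'^{-1}(\fa')$. Then $[\pi R,R']\subseteq S$.

For $0\le k\le j$ define
\[
X_k=\{m\in M_0:[\fa,m]\subseteq S,\ [\pi y''_i,m]\in S\text{ for }i\le k\}.
\]
This is a descending chain of lattices containing $R'$. For each $k\ge1$ in turn we take $y''_k$ generic, as in Lemma~\ref{derivative}, for the maps $y\mapsto s+[\pi y,m]$ with $s\in S$ and $m\in X_{k-1}$. In all we have discarded a set of relative measure at most $(j+1)/(10N)$. Let $k$ be the first index minimizing $d(X_{k-1},X_k)$, and put
\[
Q=p^{-\kappa}\bigl(S+[\pi y''_k,X_{k-1}]\bigr),\qquad P=\{m\in X_j:[m,X_j]\subseteq Q\}.
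\]
Then $[P,P]\subseteq Q$, and $d(Q,S)=d(X_{k-1},X_k)+N\kappa$ satisfies the stated bound. By Lemma~\ref{derivative}(1) we have $[\pi R+\fa,X_k]\subseteq Q$. So $P$ contains $\beta(R'\cap\phi^{-1}(\fa))$, whence
\[
d(R,P)\le2f/j+Nf/j^2+O(1)\le3N^{-1/3}f+O(1).
\]
Finally, $P$ is determined by $S_0$, $M_0$, $\by$ and the $j$ classes $\phi y''_i+\fa\in Y/\fa$. We let $\mathcal P(\by)$ consist of the lattices obtained from all possible choices of these classes.
\end{proof}

We must also show that the brackets of generic elements do not absorb the elements themselves. A \emph{bracket module} is a module $\cU$ of maps $\g^J\to\g$ spanned by the constants in some lattice and by finitely many maps of the form $\by\mapsto[y_i,y_k]$ or $\by\mapsto[z,y_i]$, with $z\in\g$. From now on $Y$ is the $\Zp$-span of all the entries of $\by=(y_1,\dots,y_J)$.

\begin{lemma}\label{overlap}
Let $J\le N/100$, let $\cU$ be a bracket module, and let $\Lambda\in\cL$ and $T,t\in\Z$. Let $R$ be a lattice whose type relative to $\Lambda$ has more than $0.55N$ entries at most $T+t$. For generic $\by\in R^J$, the lattice $S=\cU(\by)$ satisfies
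\[
\ell(S)-\ell(S+Y)\ge J\bigl(T-t-100\,d(S,p^{2T}\Lambda)/N\bigr)-O(1).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{derivative}(1) to the module spanned by $\cU$ and the maps $\by\mapsto y_i$. Suppose that $\sum\beta_iy_i\in S$ with $\beta_i\in\Zp$. Differentiating this relation with respect to $y_i$, we find $z_i\in\g$ such that
\[
(\beta_i-\ad z_i)R\subseteq p^{-\kappa}(S+Y).
\]
Put $t'=\lceil100\,d(S,p^{2T}\Lambda)/N\rceil$. At most $N/100$ entries of the type of $S$ are less than $2T-t'$. So $S+Y\subseteq p^{2T-t'}\Lambda+U$ for a subspace $U$ of dimension at most $N/50$. By hypothesis $\Lambda$ has a direct summand $V$ of rank greater than $0.55N$ with $p^{T+t}V\subseteq R$. Then $V\cap U^\perp$ is a direct summand of rank greater than $N/2$. No such summand is totally isotropic, so by compactness it contains an element $x$ with $v((x,x))=O(1)$. Pair $(\beta_i-\ad z_i)p^{T+t}x$ with $x$. Since $([z_i,x],x)=0$, we get $v(\beta_i)\ge T-t-t'-O(1)$. This holds for every $i$ and every relation, and the lemma follows.
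\end{proof}

\section{Proof of the main theorem}\label{proof}

In this section $p^e$ is the index of the lattices being counted, and $A\lesssim B$ means $A\le(e+2)^{O(1)}B$.

\subsection{Lie sublattices}

\begin{definition}
If a lattice $R$ has type $\lambda$ relative to $\Lambda\in\cL$, put
\[
b(R;\Lambda,T):=d(R,p^T\Lambda)+d(p^{2T}\Lambda,R)=\sum_i\bigl((T-\lambda_i)_++(\lambda_i-2T)_+\bigr).
\]
The \emph{defect} $b(R)$ is the minimum of $b(R;\Lambda,T)$ over $\Lambda\in\cL$ and integers $T\ge0$.
\end{definition}

For $T<0$ each summand is at least $|\lambda_i|/2$. Comparing with $T=0$, we obtain
\begin{equation}\label{negative}
b(R)\le2\,b(R;\Lambda,T)\qquad\text{for all }\Lambda\in\cL,\ T\in\Z.
\end{equation}
A sublattice of $L$ of index $p^e$ has defect at most $e$. So part (1) of Theorem~\ref{main} follows from Proposition~\ref{lower} and the next result.

\begin{proposition}\label{decay}
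The number of Lie sublattices of $L$ of index $p^e$ and defect $b$ is $\lesssim p^{\gamma e-N^{2/3}b}$.
\end{proposition}

Fix $e,b,\Lambda,T$, and let $\cR$ be the set of these sublattices whose defect is attained at $(\Lambda,T)$. Put $\xi=d(p^T\Lambda,L)$. If $\cR$ is not empty then $NT\le e+b\le2e$ and $\xi\le3e$. By Lemma~\ref{conjugates} it suffices to prove
\begin{equation}\label{goal}
|\cR|\lesssim p^{\gamma e-cT-k_0},\qquad k_0:=h\xi+N^{2/3}b.
\end{equation}
We do this in four steps. The first two use only the cone.

\medskip\noindent\emph{Step 1: the case $\xi\ge20b$.} Put $M=R+(p^T\Lambda\cap L)$ and $S=R\cap p^{2T}\Lambda$. There are $\lesssim p^{Nb}$ such pairs, and they satisfy $\ell(M)\ge NT+\xi-b$ and $\ell(S)-\ell(M)=NT-\xi+b$. Lemma~\ref{between} with $J=0$ gives
\[
|\cR|\lesssim p^{\gamma e-cT+Nb-(\gamma+\gamma_0)(\xi-b)}.
\]
This implies \eqref{goal}, as $\gamma+\gamma_0\ge N/3$. From now on $\xi<20b$, so $k_0\le2N^{2/3}b\le Nb$.

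\medskip\noindent\emph{Step 2: types far from the extremal edge.} Let $\lambda$ be the type of $R\in\cR$ relative to $\Lambda$, and define $n_i=\#\{k:\lambda_k\ge i\}$. Then
\[
e=NT-\sum_{i\le T}(N-n_i)+\sum_{i>T}n_i,\qquad b=\sum_{i\le T}(N-n_i)+\sum_{i>2T}n_i.
\]
Hence the exponent in \eqref{cartanGL} is at most
\[
\gamma e-\gamma NT+2Nb+\sum_{T<i\le2T}n_i(N-\gamma-n_i).
\]
By \eqref{gamma2} each term of the last sum is at most $\gamma N-c$. If $n_i\ge0.45N$ it is at most $\gamma N-c-N^2/1000$, because $(0.45-(\sqrt2-1))^2>1/1000$. So the lattices having at least $3000b/N$ such terms satisfy the bound \eqref{goal}, and we discard them. At most $3b/N$ indices $i>2T$ have $n_i\ge0.45N$. Thus every remaining $R$ satisfies
\begin{equation}\label{regular}
\#\{k:\lambda_k\le T+3003\,b/N\}>0.55N.
\end{equation}

The last two steps rest on the following counting principle.

\begin{lemma}\label{principle}
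There is an absolute constant $C_0\ge1$ with the following property. Let $\cR'\subseteq\cR$ consist of lattices which satisfy \eqref{regular} and lie in a fixed lattice $M_0$ with $\ell(M_0)\ge-Ce-O(1)$. Let $0\le J\le N/100$, let $\cU$ be a bracket module, and let $k\ge0$. For each $\by\in M_0^J$ let $\cM(\by)$ be a finite set of sublattices of $M_0$. For $M\in\cM(\by)$ and $S=\cU(\by)$ put
\[
\delta=2\ell(M)-\ell(S),\qquad E=b+D(M_0,p^T\Lambda)+D(M,p^T\Lambda)+D(S,p^{2T}\Lambda).
\]
Suppose that, for each $R\in\cR'$ and at least half of all $\by\in R^J$, there is $M\in\cM(\by)$ such that $S\subseteq R\subseteq M$ and
\begin{equation}\label{criterion}
\gamma\delta\ge\log_p|\cM(\by)|+C_0(J+1)E+k-O(1).
\end{equation}
Then $|\cR'|\lesssim p^{\gamma e-cT-k}$.
\end{lemma}

\begin{proof}
Fix a subspace $Z\subseteq\g$ of codimension $J$. Applying \eqref{gauss} to a $J\times J$ determinant, we see that $Y+Z$ has index $O(1)$ in $R+Z$ for generic $\by\in R^J$. By \eqref{regular} and Lemma~\ref{overlap}, generic $\by$ also satisfy
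\begin{equation}\label{SY}
\ell(S+Y)\le\ell(S)-JT+CJE/N+O(1).
\end{equation}
So there is a set $\Omega_R\subseteq R^J$, of volume at least $p^{-Je}/4$, on which both properties hold and a lattice $M$ as in the hypothesis exists.

Fix $\by$ and $M$, and consider those $R$ with $\by\in\Omega_R$ for which this $M$ serves. The lattice $R\cap(S+Y+Z)$ has index $O(1)$ in $R$, so it determines $R$ up to $O(1)$ choices. It lies between $S+Y$ and $M\cap(S+Y+Z)$, and the quotient of these two lattices is generated by $N-J$ elements. By Lemma~\ref{between}, the number of such $R$ is
\[
\lesssim p^{(\gamma-J)(e-\ell(M))+\gamma_J(\ell(S+Y)-\ell(M))}.
\]
Write $\ell(M)=NT+g_1$ and $\ell(S)=2NT-g_2$. Then $\delta=2g_1+g_2$ and $|g_1|+|g_2|\le E$. Also $\ell(M)-\ell(M_0)\le E$ and $|\gamma_J-\gamma|\le J+1$. Using \eqref{SY}, we find that the last exponent is at most
\[
-J(e-\ell(M_0))+\gamma e-cT-\gamma\delta+C_0(J+1)E+O(1)
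\]
for an absolute constant $C_0$. Sum over $M$, using \eqref{criterion}. It follows that each $\by$ lies in $\lesssim p^{-J(e-\ell(M_0))+\gamma e-cT-k}$ of the sets $\Omega_R$. These sets lie in $M_0^J$, which has volume $p^{-J\ell(M_0)}$, and the lemma follows.
\end{proof}

Put $C_1=10^6C_0$ and $\tau(R)=\max\{\tau_\Lambda(p^{-T}R),\tau_\Lambda(p^{2T}R^*)\}$.

\medskip\noindent\emph{Step 3: lattices with $\tau(R)\ge C_1b$.} Put $M_0=R+p^T\Lambda$ and $S_0=R\cap p^{2T}\Lambda$. There are two possibilities.
\begin{itemize}
\item[(i)] Some $z\in R\subseteq p^{T-b}\Lambda$ has $\tau_\Lambda(p^{-T}z)\ge C_1b$. Replace $z$ by a fixed representative of its class modulo $p^{T+b}\Lambda$. As $[p^{T+b}\Lambda,R]\subseteq R$, we still have $[z,R]\subseteq R$. Let $u:M_0\to\g/S_0$ be induced by $\ad z$.
\item[(ii)] Some $z\in R^*\subseteq p^{-2T-b}\Lambda^*$ has $\tau_\Lambda(p^{2T}z)\ge C_1b$. Replace $z$ by a fixed representative modulo $p^{2b-2T}\Lambda$. We still have $\omega(z,R,R)\subseteq\Zp$. Let $u:M_0\to\g/M_0^*$ be induced by $\ad z$.
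\end{itemize}
There are $\lesssim p^{4Nb}$ choices for $(M_0,S_0,z)$. Fix one. It is then enough to apply Lemma~\ref{principle} with $k=5Nb$. In both cases $s:=\log_p|u(M_0)|\ge C_1b-O(1)$.

We shall always take $S\supseteq S_0$ and $C_0(J+1)\le N/100$. Then
\[
\delta\ge2d(M_0,M)+d(S,S_0)-2b,\qquad E\le\delta+5b,
\]
so \eqref{criterion} follows from
\begin{equation}\label{criterion2}
\delta/7\ge N^{-1}\log_p|\cM(\by)|+6b-O(1).
\end{equation}

First consider those $R$ with $|u(R)|\le p^{s/10}$. Take $J=0$ and $S=S_0$. Let $\cM$ consist of the sublattices of $M_0$ containing $\ker u$ with index at most $p^{s/10}$. Then $|\cM|\le p^{Ns/10}$, and $M=R+\ker u$ gives $\delta\ge1.8s-2b$. So \eqref{criterion2} holds.

For the other $R$ take $J=\lfloor N/(200C_0)\rfloor$. Write $u(R)$ as a sum of $N$ cyclic groups and project onto the $J$ largest. By \eqref{gauss}, generic $\by\in R^J$ satisfy
\[
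\log_p|u(Y)|\ge\frac{Js}{10N}-O(1)\ge44b-O(1).
\]
In case (i) put $S=S_0+[z,Y]$ and $M=M_0$. In case (ii) put $S=S_0$ and $M=(M_0^*+[z,Y])^*$. In both cases $S\subseteq R\subseteq M$ and $\delta\ge\log_p|u(Y)|-2b$. So \eqref{criterion2} holds with $\cM(\by)=\{M\}$.

\medskip\noindent\emph{Step 4: lattices with $\tau(R)<C_1b$.} Apply Lemma~\ref{hull} to $p^{-T}R$ and to $p^{2T}R^*$. This gives lattices $S_0\subseteq R\subseteq M_0$ with
\[
D(M_0,p^T\Lambda)+D(S_0,p^{2T}\Lambda)\le Cb+O(1),
\]
taken from a set of at most $p^{C\sqrt Nb+O(1)}$ pairs. Fix one pair. It is enough to apply Lemma~\ref{principle} with $k=3N^{2/3}b$.

Take $J=3j$, with $S$ and $f$ as in Lemma~\ref{container}. Let $\cM(\by)$ consist of the sublattices $M$ of $M_0$ which contain some $P\in\mathcal P(\by)$ with $d(M,P)$ at most the bound for $d(R,P)$ in that lemma. For at least half of all $\by\in R^J$ we obtain $P$ and $Q$, and we put $M=R+P\in\cM(\by)$. Since $M\subseteq M_0$ and $S\supseteq S_0$,
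\begin{equation}\label{Edelta}
E\le\delta+Cb+O(1).
\end{equation}
Both $f$ and $d(M_0,P)$ are at most $CE+O(1)$. Hence
\begin{gather}
\log_p|\cM(\by)|+C_0(J+1)E+k\le CN^{2/3}E+O(1),\label{cost}\\
d(R,P)+d(Q,S)\le CN^{-1/3}E+O(1).\label{error}
\end{gather}
Put $\delta'=2\ell(P)-\ell(Q)=\delta+2d(R,P)+d(Q,S)$, and note that $\delta'\ge-O(1)$ by Proposition~\ref{stability}(1).

Now we use the minimality of the defect. Proposition~\ref{stability}(2), applied to $P$ and $Q$, provides a pair $(\Lambda',T')$. As $d(Q,R)\le d(Q,S)$, we deduce from \eqref{negative} and \eqref{error} that
\[
b\le2\,b(R;\Lambda',T')\le CN^{1/4}\delta'+CN^{-1/3}E+O(1).
\]
Substituting in \eqref{Edelta} gives $E\le CN^{1/4}\delta'+O(1)$, since $N$ is large. By \eqref{error} again,
\[
\delta\ge\bigl(C^{-1}N^{-1/4}-CN^{-1/3}\bigr)E-O(1).
\]
So $\gamma\delta\ge C^{-1}N^{3/4}E-O(1)$ for large $N$. Comparison with \eqref{cost} yields \eqref{criterion}. This proves \eqref{goal}, and with it Proposition~\ref{decay}. Every condition imposed on $N$ has involved only absolute constants.

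\subsection{Subgroups}

The degree of subgroup growth is not a commensurability invariant, so part (2) of Theorem~\ref{main} needs a further argument. Let $\Gamma^+$ be the set of $g\in\Gamma$ such that all eigenvalues of $\Ad g$ are congruent to $1$ modulo $p^2$. Membership depends only on the characteristic polynomial modulo $p^{2N}$, so $\Gamma^+$ is open and closed. Choose an open normal uniform subgroup $\Gamma_1$ of $\Gamma$ with $\Gamma_1\subseteq\Gamma^+$ and $\log\Gamma_1\subseteq L$. Fix $\kappa_2\ge2N$ with $p^{\kappa_2}L\subseteq\log\Gamma_1$.

We use two facts from \cite[Chapters 3, 4 and 9]{DDMS}. First, the logarithm is an index-preserving bijection between the open uniform subgroups of $\Gamma_1$ and the powerful Lie sublattices of $\log\Gamma_1$. Second, every open subgroup of $\Gamma_1$ has rank at most $N$, and has a characteristic uniform subgroup of index $O(1)$. The injection $R\mapsto\exp(p^{\kappa_2}R)$ and Proposition~\ref{lower} now give the lower bound for $s_n(\Gamma)$.

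\begin{lemma}\label{invariant}
The number of Lie sublattices of $L$ of index $p^e$ which are stable under some element of $\Gamma\setminus\Gamma^+$ is $\lesssim p^{(\gamma-1)e}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{decay} we may assume that the defect $b$ is at most $N^{-2/3}e$. If $g\notin\Gamma^+$ stabilizes $R$, then so does every element of $g\exp(p^{\kappa_2}R)$. This coset is disjoint from $\Gamma^+$ and has measure $p^{-e-O(1)}$. By averaging over $\Gamma$, it suffices to show that a fixed $g\notin\Gamma^+$ stabilizes $\lesssim p^{(\gamma-2)e}$ of our lattices.

Write $\g=V_1\oplus V_2$, where the summands are $\Ad g$-invariant, the eigenvalues on $V_1$ are congruent to $1$ modulo $p^2$, and those on $V_2$ are not. Over an algebraic closure, $V_1$ is a proper subalgebra spanned by a Cartan subalgebra and some root spaces, and $V_2$ is spanned by the other root spaces. The annihilator of $V_2$ in $V_1$ is an ideal of $\g$, hence zero. So both summands have dimension at least $r$. The resultant of the two characteristic polynomials has valuation at most $2N^2$. Therefore, if $g$ stabilizes $R$ and $R_i=R\cap V_i$, then $p^{2N^2}R\subseteq R_1\oplus R_2$. It is enough to count the pairs $(R_1,R_2)$.

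Let the defect be attained at $(\Lambda,T)$, and put $M=R+p^T\Lambda$ and $S=R\cap p^{2T}\Lambda$. We have $d(p^{2T}\Lambda,L)\le b$ and $2cT\le2e$. So by Lemma~\ref{conjugates} there are $\lesssim p^{2e+hb+Nb}$ choices for $(M,S)$. Let $M_i=M\cap V_i$, and let $S_i$ be the projection of $p^{2N^2}S$ to $V_i$. Then $S_i\subseteq R_i\subseteq M_i$ and
\[
\sum_i\log_p\bigl(|M_i:S_i|\,|M_i:R_i|\bigr)\le\ell(S)+e-2\ell(M)+O(1)\le e+2b+O(1).
\]
Each $M_i$ has rank at most $N-r$. By \eqref{birkhoff} and \eqref{square} there are $\lesssim p^{\theta(N-r)(e+2b)}$ choices for $(R_1,R_2)$. The total exponent is at most $(\gamma-\theta r+3+2N^{1/3})e$, and this is at most $(\gamma-2)e$ because $r\ge\sqrt{N/3}$.
\end{proof}

Let $H$ be an open subgroup of $\Gamma$. Put $K=H\cap\Gamma_1$, let $U$ be a characteristic uniform subgroup of index $O(1)$ in $K$, and put $R=\log U$. Then $U$ is normal in $H$, of index dividing a fixed integer $m$. The lattice $R$ is stable under $H$, and $|\Gamma:H|=p^{e+O(1)}$ with $e=\ell(R)$. We count the subgroups $H$ giving rise to a given $R$.

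At each point of the compact set $\Gamma^+$, the map $g\mapsto g^m$ has invertible differential $1+\Ad g+\dots+\Ad g^{m-1}$. So the measure of $\{g\in\Gamma^+:g^m\in U\}$ is at most a constant times that of $U$, and this set contains $O(1)$ cosets of $U$. Hence $R$ arises from $O(1)$ subgroups $H\subseteq\Gamma^+$. For the same reason there are, in every case, $O(1)$ possibilities for $K$.

Given $K$, there are $\lesssim p^e$ possibilities for $H$, by the following standard argument (compare \cite{Shalev}). Fix $B=H\Gamma_1/\Gamma_1$. Then $H/K$ is a complement to $\Delta=N_{\Gamma_1}(K)/K$ in $N_{H\Gamma_1}(K)/K$. The group $\Delta$ has order at most $p^e$ and rank at most $N$. Since $\Gamma_1$ is uniform and $K\supseteq\Gamma_1^{p^e}$, its derived length is at most $1+\log_2(e+1)$. A complement lifts through a factor $\Delta_i$ of the derived series in at most $|\Delta_i|\,|H^1(B,\Delta_i)|$ ways. The cohomology group is killed by $|B|$ and generated by $N|B|$ elements, so it has order $O(1)$. Multiplying over the factors proves the claim.

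If $H\not\subseteq\Gamma^+$, then $R$ is one of the lattices in Lemma~\ref{invariant}. Together with Proposition~\ref{decay}, this shows that $\lesssim p^{\gamma e}$ subgroups $H$ correspond to each value of $e$. Summing over $e$ completes the proof of Theorem~\ref{main}.

\section{A counterexample in rank one}\label{counter}

Let $G=\SL_2$, so that $N=3$, $c=1$ and $\gamma=3/4$. For $t\in\Zp$, let $\mathfrak b_t$ be the stabilizer in $L=\mathfrak{sl}_2(\Zp)$ of the line spanned by $(1,t)$. Each $\mathfrak b_t+p^eL$ is a Lie sublattice of index $p^e$, and it determines $2t$ modulo $p^e$. Hence $s_{p^e}(L)\ge p^e/2$, in agreement with the formulae of \cite{Ilani,duS00}, and the conclusion of Theorem~\ref{main} fails.

Proposition~\ref{stability}(2) fails here too. The bracket $\bigwedge^2\g\to\g$ is an isomorphism, so $\ell([P,P])=2\ell(P)+O(1)$ for every lattice $P$, however far it is from the multiples of the conjugates of $L$. In the proof of Lemma~\ref{casimir} this appears as the eigenvalue $-1/h=-1/2$ of $\Psi$ on the constituent of highest weight $2\hr$, a coincidence which occurs only in type $A_1$.

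\end{document}
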